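# Decoupling in the trace class and the missing half of the noncommutative Davis inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the trace class $S_1$, and more generally every noncommutative $L_p$-space with $0<p\le1$, satisfies the decoupling inequality for tangent sequences. This answers a question of Cox and Veraar. We also show that every von Neumann algebra predual has the property $\mathrm{UMD}^-$. These results come from a two-sided maximal characterization of the noncommutative martingale Hardy space $\mathcal H_1$ and a dyadic analogue for $p<1$. The characterization implies $\mathcal H_1^{\max}\subset\mathcal H_1$, which answers a question of Junge and Xu. The proofs combine the asymmetric factorization of Hong, Junge and Parcet with a new determinant estimate for Cuculescu's projections.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $(\mathcal M_n)_{n\ge0}$ be a filtration with conditional expectations $\mathcal E_n$. We write $\|\cdot\|$ for the operator norm, and $\lesssim$, $\approx$ for estimates whose constants depend only on $p$. For sequences in $L_p(\mathcal M)$ put
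$$\|a\|_{C_p}=\Big\|\Big(\sum a_n^*a_n\Big)^{1/2}\Big\|_p,\qquad \|b\|_{R_p}=\|b^*\|_{C_p},\qquad \|d\|_{CR_p}=\inf_{d=a+b}\big(\|a\|_{C_p}+\|b\|_{R_p}\big).$$
For a martingale $x$ let $dx_0=x_0$ and $dx_n=x_n-x_{n-1}$. The Pisier–Xu norm $\|x\|_{\mathcal H_1}$ [PX] is the infimum defining $\|dx\|_{CR_1}$, restricted to *martingale difference sequences* $a,b$.

For $0\le\theta\le1$ let
$$\|x\|_{L_1(\ell_\infty^\theta)}=\inf\big\{\|a\|_{1/(1-\theta)}\|b\|_{1/\theta}:\ x_n=aw_nb,\ \|w_n\|\le1\big\}.$$
The case $\theta=1/2$ defines $\mathcal H_1^{\max}$.

### Previously known results

**Davis' inequality.** Classically $\mathcal H_1=\mathcal H_1^{\max}$ [Da]. The noncommutative analogue holds for $p>1$ [PX, Ju]. Junge and Xu showed that $\mathcal H_1\not\subset\mathcal H_1^{\max}$ in general, and asked whether $\mathcal H_1^{\max}\subset\mathcal H_1$ [JX, Section 4].

Hong, Junge and Parcet [HJP] repaired the failing direction by proving that $\mathcal H_1$ maps into $L_1(\ell_\infty^\theta)+L_1(\ell_\infty^{1-\theta})$ for $1/2<\theta<1$. They do not address the converse, in which a maximal function controls the square function. In that direction, Randrianantoanina's theorem [Ra] gives square functions in weak $L_1$ only.

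**Decoupling.** Let $(d_n)_{n=1}^N$ be a sequence with values in a quasi-Banach space $X$, adapted to a classical filtration $(\mathcal F_n)_{n=0}^N$. A sequence $(\tilde d_n)$ is a *decoupled tangent sequence* if, conditionally on $\mathcal F_N$, the $\tilde d_n$ are independent and $\tilde d_n$ has law $\mathcal L(d_n\mid\mathcal F_{n-1})$. The decoupling inequality bounds the moments of $\sum d_n$ by those of $\sum\tilde d_n$.

McConnell [Mc] and, independently, Hitczenko proved it in UMD spaces, hence in $S_p$ for $1<p<\infty$. Cox and Veraar proved it in commutative $L_1$ [CV1] and in commutative $L_p$ for $p<1$ [CV2]. The last problem in [CV1] asks whether it holds in $S_1$. Garling's related property $\mathrm{UMD}^-$ [Ga] is likewise known for UMD spaces and commutative $L_1$. The proofs for $L_1$ rest on Fubini's theorem and do not apply to $S_1$.

To my knowledge, both questions have remained open.

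### New results

For any sequence $x=(x_n)$ of measurable operators define
$$m_x(\lambda)=\inf\Big\{\tau(1-e):\ e\in\mathcal M\text{ a projection},\ \sup_n\|ex_ne\|\le\lambda\Big\},$$
$$\|x\|_{\Lambda_p}^p=p\int_0^\infty\lambda^{p-1}m_x(\lambda)\,d\lambda .$$
In the commutative case $\|x\|_{\Lambda_p}=\|\sup_n|x_n|\|_p$. Maximal quasi-norms of this kind were studied by Cadilhac and Ricard [CR].

**Theorem A.** *Every $L_1$-martingale satisfies*
$$\|x\|_{\mathcal H_1}\approx\|x\|_{\Lambda_1}.$$
*Consequently $\|x\|_{\mathcal H_1}\le C\|x\|_{L_1(\ell_\infty^\theta)}$ for all $\theta\in[0,1]$, and in particular $\mathcal H_1^{\max}\subset\mathcal H_1$. For each $1/2<\theta<1$, the $\mathcal H_1$ norm is equivalent on martingales to the quasi-norm of $L_1(\ell_\infty^\theta)+L_1(\ell_\infty^{1-\theta})$.*

For $p>1$, Stein's inequality [PX] turns any column-plus-row decomposition of an adapted sequence into an adapted one. Stein's inequality fails for $p\le1$, but this consequence survives. Below, $\varepsilon_n$ are independent random signs.

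**Theorem B.** *(i) Let $0<p\le1$ and $d_n\in L_p(\mathcal M_n)$ for $0\le n\le N$. Then $d_n=a_n+b_n$ with $a_n,b_n\in L_p(\mathcal M_n)$ and*
$$\|a\|_{C_p}+\|b\|_{R_p}\lesssim\|d\|_{CR_p}.$$

*(ii) Every finite $L_1$-martingale satisfies*
$$\|x\|_{\mathcal H_1}\approx\|dx\|_{CR_1}\approx\mathbb E_\varepsilon\Big\|\sum\varepsilon_ndx_n\Big\|_1\approx\max_{\pm}\Big\|\sum\pm dx_n\Big\|_1 .$$

**Theorem C.** *Let $\mathcal N$ be an arbitrary von Neumann algebra.*

*(i) The space $L_1(\mathcal N)=\mathcal N_*$ has $\mathrm{UMD}^-$. More precisely, for $1\le q<\infty$, every finite martingale difference sequence in $L_q(\Omega;L_1(\mathcal N))$ satisfies, with a universal constant $C$,*
$$\Big\|\max_n\Big\|\sum_{k\le n}d_k\Big\|_1\Big\|_{L_q(\Omega)}\le Cq\,\Big\|\mathbb E_\varepsilon\Big\|\sum_k\varepsilon_kd_k\Big\|_1\Big\|_{L_q(\Omega)}.$$

*(ii) Let $0<p\le1$ and $0<q<\infty$. Every finite adapted sequence in $L_q(\Omega;L_p(\mathcal N))$ and its decoupled tangent sequence satisfy*
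$$\mathbb E\Big\|\sum d_n\Big\|_p^q\le C_{p,q}\,\mathbb E\Big\|\sum\tilde d_n\Big\|_p^q .$$

The Cox–Veraar problem is the case $\mathcal N=B(\ell_2)$, $p=1$. The decoupling property for Rademacher chaos, which Kalton [Kt] showed to fail in $S_p$ for $p<1$, is a different property.

### Method

The key idea of [HJP] is to write a martingale as $x_n=\widehat{\mathcal E}_n(A)B$, where $A$ is a row in $L_2$ and $B$ is a fixed column. This turns square function bounds into maximal bounds.

We use it to change the filtration, since a maximal bound does not refer to any filtration. We obtain the bound in a large filtration, where every decomposition is adapted, and convert it back into a square function bound in the original filtration.

The conversion requires replacing the arbitrary projections in $m_x$ by adapted ones. We show that Cuculescu's projections [Cu] are nearly optimal for *every* self-adjoint sequence. The proof uses a log-determinant potential, in the spirit of the elliptical potential lemma of online learning [APS].

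## 2. Preliminaries

We use four published results here, and a few more that are stated in Section 6.

**(Q1)** [Ju] If $A\in L_2(\mathcal M)$, then $\mathcal E_nA=\alpha W_n\beta$ with $\|W_n\|\le1$ and $\|\alpha\|_4\|\beta\|_4\lesssim\|A\|_2$.

**(Q2)** [HJP, Theorem A(i)] For $1/2<\theta<1$, martingales satisfy $\|x\|_{L_1(\ell_\infty^\theta)}\le c_\theta\|dx\|_{C_1}$ and $\|x\|_{L_1(\ell_\infty^{1-\theta})}\le c_\theta\|dx\|_{R_1}$.

**(Q3)** [LP, PR] For $0<p\le1$, one has $\mathbb E_\varepsilon\|\sum\varepsilon_nd_n\|_p^p\approx\|d\|_{CR_p}^p$.

**(Q4)** [FK; see also HS] The determinant $\Delta(A)=\exp\tau(\log|A|)$ is multiplicative on invertible elements of $\mathcal M$, and $\Delta(e^Z)=e^{\operatorname{Re}\tau(Z)}$.

**The quasi-norm $\Lambda_p$.** Taking real or imaginary parts does not increase $m_x$. The inequality $\tau(1-e\wedge f)\le\tau(1-e)+\tau(1-f)$ gives
$$\|x+y\|_{\Lambda_p}^p\le2^p\big(\|x\|_{\Lambda_p}^p+\|y\|_{\Lambda_p}^p\big),\qquad\|x\|_{\Lambda_p}^p\le\sum_n\|x_n\|_p^p. \tag{1}$$
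These estimates justify approximating finite sequences by bounded ones.

If $x_n=aw_nb$ with $\|w_n\|\le1$ and $1/r+1/s=1/p$, then
$$\|x\|_{\Lambda_p}\le2^{1/p}\|a\|_r\|b\|_s. \tag{2}$$
To see this, normalize $\|a\|_r=\|b\|_s=1$ and take $e=1_{[0,\lambda^{p/r}]}(|a^*|)\wedge1_{[0,\lambda^{p/s}]}(|b|)$. Similarly, $-c\le x_n\le c$ implies $\|x\|_{\Lambda_p}\le\|c\|_p$.

**Compressions.** For projections $e\le f$ and $y\in\mathcal M$,
$$fyf=eye+fy(f-e)+(f-e)ye. \tag{3}$$
The three terms are orthogonal in $L_2$. Hence
$$\|fyf-eye\|_1\le2\|fyf\|\,\tau(f-e),\qquad\|fyf\|_2^2-\|eye\|_2^2\le2\|fyf\|^2\,\tau(f-e). \tag{4}$$

**A concave trace function.** Let $0<p\le1$ and $F(A)=\tau(A^{p/2})$. For $A,B\in\mathcal M_+$ with $A$ invertible,
$$F(A+B)-F(A)=\frac p2\int_0^1\tau\big((A+tB)^{p/2-1}B\big)\,dt.$$
Since $t^{p/2-1}$ is operator decreasing, it follows that
$$F(A+B)-F(A)\ge\tfrac p2\,\tau\big((A+B)^{p/2-1}B\big), \tag{5}$$
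$$F(A'+B)-F(A')\le F(A+B)-F(A)\quad\text{if }A'\ge A. \tag{6}$$
By continuity, (6) holds for all positive elements of $L_{p/2}(\mathcal M)$.

## 3. Cuculescu's projections are nearly optimal

**Lemma 1.** *Let $b\in\mathcal M_+$ and put $G(e)=\tau\log(1+ebe)$ for projections $e$. Let $e,\pi$ be orthogonal projections, $f=e+\pi$ and $c\ge1$. If $f(1+b)f\ge c\pi$, then*
$$G(f)\ge G(e)+\tau(\pi)\log c.$$
*In particular, taking $c=1$, the function $G$ is increasing.*

*Proof.* This is a Schur complement computation. Put
$$A=1+fbf,\qquad Z=(1+ebe)^{-1}eb\pi.$$
Then $Z=eZ\pi$, so $Z^2=0$ and $\tau(Z)=0$. By (Q4), both $V=1-Z=\exp(-Z)$ and $V^*$ have determinant $1$.

Let $W=V\pi=\pi-Z$. We have $V(1-\pi)=1-\pi$, $fW=W$ and $\pi W=\pi$. Moreover,
$$eAW=eb\pi-(1+ebe)Z=0.$$
Therefore $V^*AV=(1-f)+eAe+W^*AW$ is block diagonal with respect to $1-f$, $e$, $\pi$. Its last block satisfies $W^*AW\ge cW^*\pi W=c\pi$. Hence
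$$G(f)=\tau\log A=\tau\log(V^*AV)\ge G(e)+\tau(\pi)\log c.\qquad\square$$

For self-adjoint $y_0,\dots,y_N\in\mathcal M$, the Cuculescu projections at level $t$ are
$$q_{-1}=1,\qquad q_n=q_{n-1}1_{[-t,t]}(q_{n-1}y_nq_{n-1}).$$
They decrease and satisfy $\|q_ny_nq_n\|\le t$. They are adapted whenever $y$ is.

**Lemma 2.** *Suppose $b\in\mathcal M_+$ and $-\lambda(1+b)\le y_n\le\lambda(1+b)$ for all $n$. Then the Cuculescu projections at level $2\lambda$ satisfy*
$$\tau(1-q_N)\le7\,\tau\log(1+b).$$

*Proof.* Assume $\lambda=1$, and define $G$ as in Lemma 1 with $b/3$ in place of $b$. Fix $n$. Let $\pi_+$ and $\pi_-$ be the spectral projections of $q_{n-1}y_nq_{n-1}$ for $(2,\infty)$ and $(-\infty,-2)$. Then $q_{n-1}=q_n+\pi_++\pi_-$.

For either sign, the projection $f=q_n+\pi_\pm$ satisfies
$$f(1+b)f\ge\pm fy_nf\ge2\pi_\pm-2q_n.$$
Adding $2f$ and dividing by $3$ gives $f(1+b/3)f\ge\frac43\pi_\pm$. By Lemma 1,
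$$G(q_{n-1})\ge G(f)\ge G(q_n)+\tau(\pi_\pm)\log\tfrac43.$$
Average over the two signs and sum over $n$. This gives
$$\tfrac12\log\tfrac43\cdot\tau(1-q_N)\le G(1)\le\tau\log(1+b).$$
Finally, $2/\log\frac43<7$. $\square$

A *flag* is a family of projections $f_n^k\in\mathcal M_n$, indexed by $0\le n\le N$ and $k\in\mathbb Z$, that decreases in $n$, increases in $k$, and equals $1$ for large $k$. We set $f_{-1}^k=1$. The *cost* of the flag is
$$T_p(f)=\sum_k2^{kp}\tau(1-f_N^k).$$
The flag *controls* a sequence $y$ if $\|f_n^ky_nf_n^k\|\le2^k$ for all $n,k$.

The termwise meet of two flags is a flag. It controls every sequence controlled by either of them, and its cost is at most the sum of their costs.

**Proposition 3.** *Let $0<p<\infty$. Every adapted self-adjoint sequence $y_0,\dots,y_N\in\mathcal M$ is controlled by a flag with $T_p(f)\lesssim\|y\|_{\Lambda_p}^p$.*

*Proof.* We repeatedly use the following identity for $t_j\ge0$:
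$$\sum_k2^{kp}\sum_{j\ge k}t_j=(1-2^{-p})^{-1}\sum_j2^{jp}t_j. \tag{7}$$

Choose projections $r^k$ with $\sup_n\|r^ky_nr^k\|\le2^k$ and $\tau(1-r^k)\le2m_y(2^k)$. If $m_y(2^k)=0$, as happens for large $k$, then $r^k=1$ works because operator norm balls are closed in $L_2$.

Put $e^k=\bigwedge_{j\ge k}r^j$. These projections increase with $k$ and satisfy $\|e^ky_ne^k\|\le2^k$. By (7) and the monotonicity of $m_y$,
$$\sum_k2^{kp}\tau(1-e^k)\lesssim\|y\|_{\Lambda_p}^p. \tag{8}$$

Next we build a majorant from these projections (compare [CR, Section 3]). Fix $k$ and let $\pi_i=e^{k+i}-e^{k+i-1}$ for $i\ge1$. Only finitely many $\pi_i$ are nonzero. By (3),
$$y_n=e^ky_ne^k+\sum_{i\ge1}\big(e^{k+i}y_n\pi_i+\pi_iy_ne^{k+i-1}\big).$$
Using $2\cdot2^ist\le2^{-i}s^2+8^it^2$, we get for every vector $\xi$
$$|\langle y_n\xi,\xi\rangle|\le2^k\Big(\|\xi\|^2+\sum_i2\cdot2^i\|\xi\|\,\|\pi_i\xi\|\Big)\le2^k\Big(2\|\xi\|^2+\sum_i8^i\|\pi_i\xi\|^2\Big).$$
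Thus $\pm y_n\le2^{k+1}(1+b)$ with $b=\sum_i(8^i-1)\pi_i$.

Let $q_n^j$ denote the Cuculescu projections at level $2^j$. Lemma 2 gives
$$\tau(1-q_N^{k+2})\le7\log8\sum_ii\,\tau(\pi_i)\le15\sum_{j\ge k}\tau(1-e^j).$$
The family $f_n^k=\bigwedge_{j\ge k}q_n^j$ is a flag controlling $y$. Two more applications of (7), together with (8), bound its cost. $\square$

## 4. Proof of Theorem A

We first treat predictably controlled martingales. The triangular splitting below follows Randrianantoanina [Ra].

**Proposition 4.** *Let $0<p\le1$ and let $(g_n)_{n=0}^N$ be a bounded martingale with $g_0=0$. Suppose that a flag $f$ controls $g$ and that*
$$\|f_{n-1}^k\,dg_n\,f_{n-1}^k\|\le16\cdot2^k\qquad(1\le n\le N,\ k\in\mathbb Z). \tag{9}$$
*Define $a_n=\sum_ka_n^k$ and $b_n=\sum_kb_n^k$, where*
$$a_n^k=f_{n-1}^k\,dg_n\,(f_{n-1}^k-f_{n-1}^{k-1}),\qquad b_n^k=(f_{n-1}^k-f_{n-1}^{k-1})\,dg_n\,f_{n-1}^{k-1}. \tag{10}$$
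*Then $a$ and $b$ are martingale difference sequences, $dg=a+b$, and*
$$\|a\|_{C_p}^p+\|b\|_{R_p}^p\lesssim T_p(f).$$

*Proof.* The terms vanish for large $k$, so by (9) the series converge in operator norm. By (3) their sum telescopes to $dg_n$. They define martingale differences because the projections lie in $\mathcal M_{n-1}$.

Put $t_k=\tau(1-f_N^k)$ and $V_k=\sum_n\|f_{n-1}^kdg_nf_{n-1}^k\|_2^2$. The element $f_{n-1}^kdg_nf_{n-1}^k$ is orthogonal to $L_2(\mathcal M_{n-1})$. Therefore
$$\begin{aligned}V_k&=\sum_{n=1}^N\big(\|f_{n-1}^kg_nf_{n-1}^k\|_2^2-\|f_{n-1}^kg_{n-1}f_{n-1}^k\|_2^2\big)\\&=\|f_N^kg_Nf_N^k\|_2^2+\sum_{n=1}^N\big(\|f_{n-1}^kg_nf_{n-1}^k\|_2^2-\|f_n^kg_nf_n^k\|_2^2\big).\end{aligned}$$
Since $\|f_{n-1}^kg_nf_{n-1}^k\|\le17\cdot2^k$, (4) bounds the last sum by $2\cdot17^2\,4^kt_k$. Telescoping over the levels and using (4) again gives
$$\|f_N^kg_Nf_N^k\|_2^2\le2\sum_{j\le k}4^jt_{j-1}.$$
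Hence $V_k\lesssim\sum_{j\le k}4^jt_j$. As $p<2$, this yields
$$\sum_k2^{k(p-2)}V_k\lesssim T_p(f).$$

The operator $\sum_n|a_n^k|^2$ is supported under $1-f_N^{k-1}$ and has trace at most $V_k$. Hölder's inequality gives $\|a^k\|_{C_p}^p\le V_k^{p/2}t_{k-1}^{1-p/2}$. By the $p$-triangle inequality and Hölder's inequality in $k$,
$$\|a\|_{C_p}^p\le\Big(\sum_k2^{k(p-2)}V_k\Big)^{p/2}\Big(\sum_k2^{kp}t_{k-1}\Big)^{1-p/2}\lesssim T_p(f).$$
The same argument, applied to $\sum_nb_n^k(b_n^k)^*$, bounds $\|b\|_{R_p}$. $\square$

**Proof of Theorem A.** The bound $\|x\|_{\Lambda_1}\lesssim\|x\|_{\mathcal H_1}$ follows from (Q2) with $\theta=3/4$, together with (1) and (2). Once the converse is proved, the remaining assertions follow from the same three facts.

For the converse, assume first that $x=(x_n)_{n=0}^N$ is bounded and self-adjoint. Put $L=\|x\|_{\Lambda_1}$.

*Step 1: a Davis decomposition.* We have $\|dx\|_{\Lambda_1}\le2L$. By Proposition 3, some flag $f$ controls $dx$ and has $T_1(f)\lesssim L$. Put
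$$D_n^k=f_n^k\,dx_n\,f_n^k-f_n^{k-1}\,dx_n\,f_n^{k-1}.$$
Then $dx_n=\sum_kD_n^k$, $\|D_n^k\|\le2^{k+1}$ and $f_n^{k-1}D_n^kf_n^{k-1}=0$. Split $dx_n=y_n+z_n$, where
$$z_n=\sum_kf_{n-1}^{k-1}D_n^kf_{n-1}^{k-1},\qquad y_n=\sum_k\big(D_n^k-f_{n-1}^{k-1}D_n^kf_{n-1}^{k-1}\big).$$
Both are self-adjoint elements of $\mathcal M_n$, and $y_0=0$.

Apply (4) to the pair $f_n^{k-1}\le f_{n-1}^{k-1}$. This gives
$$\sum_n\|z_n\|_1\le\sum_k2^{k+2}\sum_n\tau(f_{n-1}^{k-1}-f_n^{k-1})=8\,T_1(f).$$
When $y_n$ is compressed by $f_{n-1}^j$, all terms with $k>j$ vanish. Hence
$$\|f_{n-1}^jy_nf_{n-1}^j\|\le\sum_{k\le j}2^{k+2}=8\cdot2^j.$$

Define $g_0=0$, $dg_n=y_n-\mathcal E_{n-1}y_n$ and $h=x-g$. Then $g$ satisfies (9). Also $dh_0=z_0$ and $dh_n=z_n-\mathcal E_{n-1}z_n$ for $n\ge1$, so
$$\|h\|_{\mathcal H_1}\le\sum_n\|dh_n\|_1\lesssim L.$$

*Step 2: the predictable part.* Since $\pm h_n\le\sum_k|dh_k|$, we have $\|h\|_{\Lambda_1}\lesssim L$. Hence $\|g\|_{\Lambda_1}\lesssim L$. By Proposition 3, a second flag of cost $\lesssim L$ controls $g$. Its meet with $f$ satisfies the hypotheses of Proposition 4. Thus $\|g\|_{\mathcal H_1}\lesssim L$, and so $\|x\|_{\mathcal H_1}\lesssim L$.

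*Step 3: general martingales.* Taking real and imaginary parts removes self-adjointness. Approximating $x_N$ in $L_1$ by bounded elements and using (1) covers all finite martingales.

Now let $x$ be an infinite martingale with $\|x\|_{\Lambda_1}=L<\infty$. For an interval $I$, let $x_I$ be the martingale with differences $1_I(n)dx_n$. Positive operators satisfy the reverse triangle inequality $\sum\|A_j\|_{1/2}\le\|\sum A_j\|_{1/2}$. Restricting a decomposition of $x_{[0,N]}$ to disjoint intervals $I_j\subset[0,N]$ therefore gives
$$\Big(\sum_j\|x_{I_j}\|_{\mathcal H_1}^2\Big)^{1/2}\le\|x_{[0,N]}\|_{\mathcal H_1}\lesssim L.$$
It follows that $(x_{[0,N]})_N$ is Cauchy in the $\mathcal H_1$ norm.

Partition the indices into consecutive finite intervals $I_0,I_1,\dots$ with $\|x_{I_j}\|_{\mathcal H_1}\le2^{-j}L$ for $j\ge1$. Concatenating nearly optimal decompositions on these intervals gives $\|x\|_{\mathcal H_1}\lesssim L$. $\square$

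## 5. Changing the filtration

Throughout this section $0<p\le1$. The next lemma is the factorization of [HJP] in this range of $p$. The explicit choice of $A$ and $B$ comes from the algebraic atomic decomposition of Chen, Randrianantoanina and Xu [CRX].

**Lemma 5.** *Let $(x_n)_{n=0}^N$ be a bounded martingale with $x_0=0$. Then*
$$\|x_N\|_p+\|x\|_{\Lambda_p}\lesssim\Big\|\Big(\sum_n\mathcal E_{n-1}|dx_n|^2\Big)^{1/2}\Big\|_p.$$

*Proof.* Fix $\delta>0$ and put $s_k=(\delta+\sum_{1\le i\le k}\mathcal E_{i-1}|dx_i|^2)^{1/2}$. Let $\Gamma_1=s_1^{2-p}$ and $\Gamma_j=s_j^{2-p}-s_{j-1}^{2-p}$ for $j\ge2$. Then $s_j,\Gamma_j\in\mathcal M_{j-1}$ for $j\ge1$, and $\Gamma_j\ge0$ by operator monotonicity.

In $\mathcal M\otimes B(\ell_2^N)$, with the trace $\tau\otimes\mathrm{Tr}$, define
$$A=\sum_j\Big(\sum_{k\ge j}dx_k\,s_k^{p-2}\Gamma_j^{1/2}\Big)\otimes e_{1j},\qquad B=\sum_j\Gamma_j^{1/2}\otimes e_{j1}.$$
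Let $\widehat{\mathcal E}_n=\mathcal E_n\otimes\mathrm{id}$. Since $\sum_{j\le k}\Gamma_j=s_k^{2-p}$, we have
$$\widehat{\mathcal E}_n(A)B=x_n\otimes e_{11}.$$
By orthogonality and (5),
$$\|A\|_2^2=\sum_k\tau\big(s_k^{p-2}|dx_k|^2\big)=\sum_k\tau\big(s_k^{p-2}(s_k^2-s_{k-1}^2)\big)\le\frac2p\,\tau(s_N^p).$$
If $1/t=1/p-1/2$, then $\|B\|_t^t=\tau(s_N^p)$.

By (Q1), $x_n\otimes e_{11}=(e_{11}\alpha)W_n(\beta B)$. Take polar decompositions
$$e_{11}\alpha=(a\otimes e_{11})U,\qquad\beta B=V(b\otimes e_{11}).$$
Then $x_n=aw_nb$, where the contraction $w_n$ is the $(1,1)$ entry of $UW_nV$. With $1/r=1/4+1/t$,
$$\|a\|_4\|b\|_r\lesssim\|A\|_2\|B\|_t\lesssim\|s_N\|_p.$$
Since $1/4+1/r=1/p$, Hölder's inequality and (2) apply. Let $\delta\to0$. $\square$

A *sign martingale* is a sequence $X_n=\sum_{k=1}^n\varepsilon_kv_k$, $0\le n\le N$, such that:

- $v_k\in L_p(\mathcal M_{k-1})$;
- $\varepsilon_k\in\mathcal M_k$ is a self-adjoint unitary, central in $\mathcal M$, with $\mathcal E_{k-1}\varepsilon_k=0$.

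Operator-valued dyadic martingales are examples. Let $\|v\|_{\mathrm{pr}}$ be the infimum defining $\|v\|_{CR_p}$, restricted to $a_k,b_k\in L_p(\mathcal M_{k-1})$. For sign martingales, Theorem A extends below $p=1$.

**Proposition 6.** *Every sign martingale satisfies*
$$\|X_N\|_p\lesssim\|v\|_{\mathrm{pr}}\approx\|X\|_{\Lambda_p}.$$

*Proof.* Let $v=a+b$ be a predictable decomposition. After approximation, apply Lemma 5 to $\sum\varepsilon_ka_k$ and to $\sum\varepsilon_kb_k^*$. This gives $\|X_N\|_p+\|X\|_{\Lambda_p}\lesssim\|v\|_{\mathrm{pr}}$.

For the converse we may assume that $v$ is bounded and self-adjoint. Set $v_{N+1}=0$. Both $(X_n)$ and $(v_{n+1})$ are adapted, and
$$\|v\|_{\Lambda_p}=\|dX\|_{\Lambda_p}\le2\|X\|_{\Lambda_p}.$$
By Proposition 3, one flag of cost $\lesssim\|X\|_{\Lambda_p}^p$ controls both sequences. Proposition 4 then applies to $g=X$. By (10), each part of the resulting decomposition of $\varepsilon_nv_n$ is $\varepsilon_n$ times an element of $\mathcal M_{n-1}$. Hence $\|v\|_{\mathrm{pr}}\lesssim\|X\|_{\Lambda_p}$. $\square$

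**Proof of Theorem B.** Let $\varepsilon_1,\dots,\varepsilon_{N+1}$ be the coordinates of $\{-1,1\}^{N+1}$, and let $\mathcal A_n$ be the algebra generated by the first $n$ of them. In $L_p(\mathcal A_{N+1}\otimes\mathcal M)$ consider
$$X_n=\sum_{k=1}^n\varepsilon_k\otimes d_{k-1},\qquad0\le n\le N+1.$$
This is a sign martingale for each of the two filtrations $(\mathcal A_n\otimes\mathcal M)_n$ and $(\mathcal A_n\otimes\mathcal M_n)_n$.

In the first filtration, every decomposition of $d$ in $L_p(\mathcal M)$ is predictable. Proposition 6 gives
$$\|X\|_{\Lambda_p}\lesssim\|d\|_{CR_p}. \tag{11}$$

(i) Apply Proposition 6 in the second filtration. We obtain $d_n=a_n(\varepsilon)+b_n(\varepsilon)$ with $a_n(\varepsilon),b_n(\varepsilon)\in L_p(\mathcal M_n)$ and
$$\mathbb E_\varepsilon\big(\|a(\varepsilon)\|_{C_p}^p+\|b(\varepsilon)\|_{R_p}^p\big)\lesssim\|d\|_{CR_p}^p.$$
Choose an $\varepsilon$ at which the integrand is at most its mean.

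(ii) Take $p=1$ and $d=dx$. The algebra $\mathcal A_{N+1}\otimes\mathcal M$ is a finite direct sum of copies of $\mathcal M$, so $\|X\|_{\Lambda_1}=\mathbb E_\varepsilon\|X(\varepsilon)\|_{\Lambda_1}$. For fixed $\varepsilon$, the sequence $(X_{n+1}(\varepsilon))_n$ is an $(\mathcal M_n)$-martingale with the same $\mathcal H_1$ norm as $x$. Theorem A, (11) and (Q3) now give
$$\|x\|_{\mathcal H_1}\lesssim\|dx\|_{CR_1}\lesssim\mathbb E_\varepsilon\Big\|\sum\varepsilon_{n+1}dx_n\Big\|_1\le\max_\pm\Big\|\sum\pm dx_n\Big\|_1.$$
The last quantity is $\lesssim\|x\|_{\mathcal H_1}$ by (Q2) and Hölder's inequality. $\square$

## 6. Proof of Theorem C

We first treat $\mathcal N=\mathcal M$ with a tracial state. We identify $L_p(\Omega;L_p(\mathcal M))$ with $L_p(L_\infty(\Omega)\bar\otimes\mathcal M)$, and use the filtration $L_\infty(\Omega,\mathcal F_n)\bar\otimes\mathcal M$.

### The property $\mathrm{UMD}^-$

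Let $x_n=\sum_{k=0}^nd_k$ for $n\le N$, where $d_0$ need not have mean zero. Put $Y=\mathbb E_\varepsilon\|\sum\varepsilon_kd_k\|_1$. By Theorem B(ii) and (Q2), we can write $x_n=aw_nb+a'w_n'b'$ with contractions $w_n,w_n'$ and
$$\|a\|_4\|b\|_{4/3}+\|a'\|_{4/3}\|b'\|_4\lesssim\mathbb EY.$$
Partition $\Omega$ into measurable sets $\Omega_n$ on which $\max_k\|x_k\|_1$ is attained at $k=n$. Their indicators are central, so
$$\sum_n1_{\Omega_n}x_n=a\Big(\sum_n1_{\Omega_n}w_n\Big)b+a'\Big(\sum_n1_{\Omega_n}w_n'\Big)b'.$$
The sums in parentheses are contractions. Hölder's inequality gives
$$\mathbb E\max_n\|x_n\|_1\le C\,\mathbb EY. \tag{12}$$

Let $A_n=\max_{k\le n}\|x_k\|_1$ and $A_{-1}=0$. For $E\in\mathcal F_n$, apply (12) to $(1_Ed_k)_{k\ge n}$ with the filtration $(\mathcal F_k)_{k\ge n}$. Deleting terms does not increase a Rademacher average. Therefore
$$\mathbb E[A_N-A_{n-1}\mid\mathcal F_n]\le\mathbb E[CY\mid\mathcal F_n]\qquad(0\le n\le N).$$
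For an adapted increasing process, the Garsia–Neveu lemma [Gar] says that this implies $\|A_N\|_q\le Cq\|Y\|_q$. This is (i).

### Decoupling

Let $0<p\le1$. For a finite sequence $u$ in $L_p(\Omega;L_p(\mathcal M))$ put
$$\rho(u)=\mathbb E\,\mathbb E_\varepsilon\Big\|\sum\varepsilon_nu_n\Big\|_p^p.$$
This depends only on the law of $u$. By (Q3), applied in $L_\infty(\Omega)\bar\otimes\mathcal M$, we have $\rho(u)\approx\|u\|_{CR_p}^p$.

Two adapted sequences are *tangent* if their $n$-th terms have the same conditional law given $\mathcal F_{n-1}$, for every $n$. A sequence $u$ is *conditionally symmetric* if it is tangent to $-u$.

**Lemma 7.** *If $u$ and $v$ are tangent, then $\rho(v)\lesssim\rho(u)$.*

*Proof.* By Theorem B(i), $u=a+b$ with $a,b$ adapted and $\|a\|_{C_p}^p+\|b\|_{R_p}^p\lesssim\rho(u)$. We transfer this decomposition to $v$.

All the variables take values in a separable closed subspace. By disintegration and randomization [Ka, Theorem 6.3 and Lemma 3.22], there are maps $\phi_n(\omega,y,t)$, measurable for the product of $\mathcal F_{n-1}$ with the Borel $\sigma$-algebras, with the following property. For $U$ uniform on $[0,1]$, the law of $\phi_n(\omega,y,U)$ is the conditional law of $a_n$ given $\mathcal F_{n-1}$ and $u_n=y$.

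Adjoin independent uniform variables $U_n$, revealing $U_n$ at time $n$. Set
$$a_n'=\phi_n(\omega,v_n,U_n),\qquad b_n'=v_n-a_n'.$$
In the enlarged filtration, $(a',b')$ is tangent to $(a,b)$, and $v=a'+b'$.

We claim that $\|a'\|_{C_p}^p\le2\|a\|_{C_p}^p$. Put
$$S_n=\sum_{k\le n}|a_k|^2,\qquad Q_n=S_n+\sum_{k\le n}|a_k'|^2.$$
Two applications of (6) give, pointwise on $\Omega$,
$$F(Q_n)-F(Q_{n-1})\le\big[F(S_{n-1}+|a_n|^2)-F(S_{n-1})\big]+\big[F(S_{n-1}+|a_n'|^2)-F(S_{n-1})\big].$$
The two brackets have the same expectation by tangency. Summing over $n$ yields
$$\|a'\|_{C_p}^p\le\mathbb EF(Q_N)\le2\,\mathbb EF(S_N)=2\|a\|_{C_p}^p.$$
Likewise $\|b'\|_{R_p}^p\le2\|b\|_{R_p}^p$. Hence $\rho(v)\approx\|v\|_{CR_p}^p\lesssim\rho(u)$. $\square$

**Lemma 8.** *If $u$ is conditionally symmetric, then $\mathbb E\|\sum u_n\|_p^p\lesssim\rho(u)$.*

*Proof.* Adjoin independent signs $\varepsilon_n$, and put $v_n=\varepsilon_nu_n$ and $v_{N+1}=0$. The $\sigma$-algebras
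$$\mathcal G_n=\sigma(\mathcal F_n,\varepsilon_1,\dots,\varepsilon_n,v_{n+1})$$
form a filtration for which $v$ is predictable.

Given $\mathcal F_{n-1}$ and the earlier signs, $(\varepsilon_n,u_n)$ has the same law as $(-\varepsilon_n,-u_n)$. This reflection fixes $v_n$, so $\mathbb E[\varepsilon_n\mid\mathcal G_{n-1}]=0$. Thus the partial sums of $\sum u_n=\sum\varepsilon_nv_n$ form a sign martingale. By Proposition 6 and Theorem B(i),
$$\mathbb E\Big\|\sum u_n\Big\|_p^p\lesssim\|v\|_{\mathrm{pr}}^p\lesssim\|v\|_{CR_p}^p\approx\rho(v)=\rho(u).\qquad\square$$

We now prove (ii) for $q=p$ by symmetrization, as in [Hi]. Let $\tilde d'$ be a copy of $\tilde d$ that is conditionally independent of it given $\mathcal F_N$. Consider the filtration
$$\mathcal K_n=\sigma(\mathcal F_n,\ \tilde d_k,\tilde d_k':k\le n).$$
The conditional law of $(\tilde d_k,\tilde d_k')_{k\le n}$ given $\mathcal F_N$ is an $\mathcal F_{n-1}$-measurable product measure. It follows that $d_n,\tilde d_n,\tilde d_n'$ are independent and identically distributed given $\mathcal K_{n-1}$.

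So $d-\tilde d$ is conditionally symmetric and tangent to $\tilde d'-\tilde d$. By Lemmas 8 and 7,
$$\mathbb E\Big\|\sum(d_n-\tilde d_n)\Big\|_p^p\lesssim\rho(d-\tilde d)\lesssim\rho(\tilde d'-\tilde d)=\mathbb E\Big\|\sum(\tilde d_n'-\tilde d_n)\Big\|_p^p\le2\,\mathbb E\Big\|\sum\tilde d_n\Big\|_p^p.$$
The equality holds because the $\tilde d_n'-\tilde d_n$ are independent and symmetric given $\mathcal F_N$. The $p$-triangle inequality now gives (ii) for $q=p$.

### Arbitrary algebras and moments

A separable subspace of $L_p(\mathcal N)$ lies in the $L_p$-space of a $\sigma$-finite corner, so we may assume that $\mathcal N$ is $\sigma$-finite. By Haagerup's reduction theorem [HJX, Theorem 3.1], $L_p(\mathcal N)$ then embeds isometrically in the closure of an increasing union of spaces $Z_j$. Each $Z_j$ is isometric to the $L_p$-space of an algebra with a faithful normal tracial state.

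For (i), approximate the final value of the martingale by simple functions with values in $\bigcup Z_j$, and take conditional expectations.

For (ii) with $q=p$, work on a separable subspace containing the ranges. Choose finitely valued Borel maps $\psi_i$ into $\bigcup Z_j$ such that $\psi_i(y)\to y$ and $\|\psi_i(y)\|_p\le2\|y\|_p$. Then $(\psi_i(\tilde d_n))_n$ is a decoupled tangent sequence of $(\psi_i(d_n))_n$, and dominated convergence applies.

Finally, Cox and Veraar proved that a quasi-Banach space satisfying the decoupling inequality for one moment in $(0,\infty)$ satisfies it for all such moments [CV2, Section 4]. This gives (ii) for every $q$. The constants are bounded independently of $\mathcal N$, since otherwise the inequality would fail in a direct sum of algebras. $\square$

## References

[APS] Y. Abbasi-Yadkori, D. Pál, C. Szepesvári, *Improved algorithms for linear stochastic bandits*, Adv. Neural Inf. Process. Syst. 24 (2011).

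[CR] L. Cadilhac, É. Ricard, *Revisiting the Marcinkiewicz theorem for non commutative maximal functions*, arXiv:2210.17201.

[CRX] Z. Chen, N. Randrianantoanina, Q. Xu, *Atomic decompositions for noncommutative martingales*, arXiv:2001.08775.

[CV1] S. Cox, M. Veraar, *Some remarks on tangent martingale difference sequences in $L^1$-spaces*, Electron. Commun. Probab. 12 (2007), 421–433.

[CV2] S. Cox, M. Veraar, *Vector-valued decoupling and the Burkholder–Davis–Gundy inequality*, Illinois J. Math. 55 (2011), 343–375.

[Cu] I. Cuculescu, *Martingales on von Neumann algebras*, J. Multivariate Anal. 1 (1971), 17–27.

[Da] B. Davis, *On the integrability of the martingale square function*, Israel J. Math. 8 (1970), 187–190.

[FK] B. Fuglede, R. V. Kadison, *Determinant theory in finite factors*, Ann. of Math. 55 (1952), 520–530.

[Ga] D. J. H. Garling, *Random martingale transform inequalities*, in Probability in Banach Spaces 6, Birkhäuser, 1990, 101–119.

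[Gar] A. M. Garsia, *Martingale Inequalities: Seminar Notes on Recent Progress*, Benjamin, 1973.

[Hi] P. Hitczenko, *On a domination of sums of random variables by sums of conditionally independent ones*, Ann. Probab. 22 (1994), 453–468.

[HJP] G. Hong, M. Junge, J. Parcet, *Algebraic Davis decomposition and asymmetric Doob inequalities*, Comm. Math. Phys. 346 (2016), 995–1019.

[HJX] U. Haagerup, M. Junge, Q. Xu, *A reduction method for noncommutative $L_p$-spaces and applications*, Trans. Amer. Math. Soc. 362 (2010), 2125–2165.

[HS] U. Haagerup, H. Schultz, *Brown measures of unbounded operators affiliated with a finite von Neumann algebra*, Math. Scand. 100 (2007), 209–263.

[Ju] M. Junge, *Doob's inequality for non-commutative martingales*, J. Reine Angew. Math. 549 (2002), 149–190.

[JX] M. Junge, Q. Xu, *On the best constants in some non-commutative martingale inequalities*, Bull. London Math. Soc. 37 (2005), 243–253.

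[Ka] O. Kallenberg, *Foundations of Modern Probability*, 2nd ed., Springer, 2002.

[Kt] N. J. Kalton, *Rademacher series and decoupling*, New York J. Math. 11 (2005), 563–595.

[LP] F. Lust-Piquard, G. Pisier, *Non commutative Khintchine and Paley inequalities*, Ark. Mat. 29 (1991), 241–260.

[Mc] T. R. McConnell, *Decoupling and stochastic integration in UMD Banach spaces*, Probab. Math. Statist. 10 (1989), 283–295.

[PR] G. Pisier, É. Ricard, *The non-commutative Khintchine inequalities for $0<p<1$*, J. Inst. Math. Jussieu 16 (2017), 1103–1123.

[PX] G. Pisier, Q. Xu, *Non-commutative martingale inequalities*, Comm. Math. Phys. 189 (1997), 667–698.

[Ra] N. Randrianantoanina, *A weak type inequality for non-commutative martingales and applications*, Proc. London Math. Soc. 91 (2005), 509–542.
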